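\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\Mhat}{\widehat{\mathcal{M}}}
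\newcommand{\Sbar}{\overline{S}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\eps}{\varepsilon}
\newcommand{\phz}{\varphi}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Tst}{T_{\mathrm{st}}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ti}{ti}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sgn}{sgn}

\title{Semistable lifts of Breuil modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a $p$-adic field of ramification index $e$, and let $\lambda$ be a regular Hodge type of arbitrary rank with weights in $[0,h]$, where $eh<p-1$.
We determine which mod $p$ representations of $G_K$ have a semistable lift of Hodge type $\lambda$: a Breuil module lifts to a strongly divisible module of type $\lambda$ exactly when its elementary divisors are bounded by $\lambda$.
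For semisimple representations this gives, in regular weights, the converse of the Caruso--Savitt inequality between the Hodge polygon and the tame inertia polygon.
It also shows that the existence of such a lift depends only on the restriction to inertia.
\end{abstract}
\maketitle

\section{Introduction}

The local problem underlying the weight part of Serre's conjecture and the Breuil--M\'ezard conjecture is to decide which mod $p$ Galois representations have lifts with prescribed $p$-adic Hodge theoretic invariants.
In arbitrary dimension it has been studied for crystalline lifts \cite{FL,Bar,BGK} and for potentially crystalline lifts of generic tame type \cite{MLM}.
In these settings the monodromy operator vanishes.

Much less is known about semistable lifts.
Caruso and Savitt \cite[Th\'eor\`eme 1.1]{CS} found a necessary condition in small weights: the tame inertia polygon of the reduction lies above the Hodge polygon and has the same endpoints.
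For two-dimensional representations of $G_{\Q_p}$, the calculations of \cite{BM,GP} show that all the polygons allowed by this inequality occur.
There are further results in dimension two \cite{BeLL,CG,HP}, and in dimension three for $G_{\Q_p}$ and weights $(0,1,2)$ \cite{Park}.
These works start from an explicit family of representations in characteristic zero and compute its reductions.
As far as we know, no criterion has been available in arbitrary dimension, even for semisimple representations of $G_{\Q_p}$ and weights $(0,1,\dots,n-1)$.
Related questions about lifts of torsion representations are raised in \cite[\S5]{CL}.

\subsection{The main result}

Let $K/\Q_p$ be a finite extension with ramification index $e$ and residue field $k$.
Throughout the paper $h\geq 1$ is an integer such that
\[
eh<p-1.
\]
A \emph{Hodge type in $[0,h]$} is a collection $\lambda=(\lambda_\kappa)$ of tuples of integers $h\geq\lambda_{\kappa,1}\geq\dots\geq\lambda_{\kappa,n}\geq0$, indexed by the embeddings $\kappa:K\hookrightarrow\overline{\Q}_p$.
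It is \emph{regular} if every $\lambda_\kappa$ has distinct entries.
For an embedding $\sigma_j:k\hookrightarrow\Fbar$, let $\mu(\lambda)^{(j)}\in\Z^n$ be the sum of the $\lambda_\kappa$ with $\kappa$ above $\sigma_j$.

A Breuil module $\cM$ of weight $h$ gives a mod $p$ representation $\Tst(\cM)$ of $G_K$.
The elementary divisors of its filtration give a nonincreasing tuple $\nu(\cM)^{(j)}\in\Z^n$ for each $j$ (see \S\ref{sec:breuil}).
We compare such collections of tuples using the dominance order at every $j$.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $\lambda$ be a regular Hodge type in $[0,h]$.
A continuous representation $\rhobar:G_K\to\GL_n(\Fbar)$ has a semistable lift of Hodge type $\lambda$ if and only if $\rhobar\cong\Tst(\cM)$ for a Breuil module $\cM$ with $\nu(\cM)\leq\mu(\lambda)$.
More precisely, after an extension of coefficients, every such $\cM$ is the reduction of a strongly divisible module of Hodge type $\lambda$.
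\end{thm}

\begin{rmk}
\begin{enumerate}
\item There is no genericity or semisimplicity hypothesis on $\rhobar$.
The necessity of the condition is essentially contained in \cite[\S3.2]{CS}; the new statement is its sufficiency.
\item In general the lift cannot be chosen crystalline (Remark \ref{rmk:examples}), and the theorem is false for irregular $\lambda$ (Remark \ref{rmk:irregular}).
\item The bound $eh<p-1$ is the one in \cite{CS}, whose inequality can fail when $eh=p-1$.
We do not treat larger weights or nontrivial inertial types.
\end{enumerate}
\end{rmk}

The proof does not compute any reductions.
A strongly divisible module has a filtration and a connection, which satisfy Griffiths transversality, and the connection commutes with Frobenius.
We first drop the last condition and let the connection vary freely.
This gives a local model $\cY_\lambda$, and we show that its special fibre contains every point allowed by the obvious conditions (Theorem \ref{thm:flat}).
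Compatibility with Frobenius then amounts to finitely many equations on a torsor over a product of such models.
An estimate for nilpotent orbits shows that, modulo $p$, their zero locus has codimension equal to their number.
Krull's theorem now produces a solution in characteristic zero.

Several of the ideas have precedents.
The deformed affine Springer fibres of \S\ref{sec:generic} were introduced, at Iwahori level, in \cite[\S4]{MLM}.
Degenerations of flag varieties inside affine Grassmannians and affine flag varieties are analysed through character identities in \cite{Bar}, and through equivariant localization in \cite{FLH}; we use this method in Proposition \ref{prop:limit}.
Obtaining flatness by counting equations is familiar from moduli of Langlands parameters at $\ell\neq p$, as in \cite{Helm}.

\subsection{Local applications}

For semisimple representations the criterion can be stated without Breuil modules.
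Let $\ti(\rhobar)$ be the collection of labelled tame inertia weights of $\rhobar$ (see \S\ref{sec:tame}).
The following is an analogue of the converse to Mazur's inequality proved by Kottwitz and Rapoport \cite{KR}.

\begin{thm}[Theorem \ref{thm:tame}]
Let $\lambda$ be a regular Hodge type in $[0,h]$.
A semisimple $\rhobar:G_K\to\GL_n(\Fbar)$ has a semistable lift of Hodge type $\lambda$ if and only if $\ti(\rhobar)\leq\mu(\lambda)$.
\end{thm}

For arbitrary representations we obtain a change of weight theorem and an invariance property.

\begin{thm}[Corollaries \ref{cor:weight} and \ref{cor:inertia}]
Let $\lambda$ be a regular Hodge type in $[0,h]$, and let $\rhobar:G_K\to\GL_n(\Fbar)$ be continuous.
\begin{enumerate}
\item Suppose that $\rhobar$ has a semistable lift of a possibly irregular Hodge type $\lambda'$ in $[0,h]$, with $\mu(\lambda')\leq\mu(\lambda)$.
Then it has a semistable lift of Hodge type $\lambda$.
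\item Whether $\rhobar$ has a semistable lift of Hodge type $\lambda$ depends only on $\rhobar|_{I_K}$.
\end{enumerate}
\end{thm}

\subsection{Notation}

The coefficient field $E\subset\overline{\Q}_p$ is finite over $\Q_p$ and contains all conjugates of $K$.
It has ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$.
We enlarge $E$ whenever necessary.

\subsubsection{Weights and lattices}
Put $d=n(n-1)/2$ and $\eta=(n-1,\dots,1,0)$.
Let $\omega_i=(1,\dots,1,0,\dots,0)$, with $i$ entries equal to $1$.
Let $T\subset\GL_n$ be the diagonal torus and $W$ the group of permutation matrices.
An element $\nu\in\Z^n$ is dominant if its \emph{gaps} $\nu_i-\nu_{i+1}$ are nonnegative, and $\eps^+$ denotes the dominant element of $W\eps$.
We write $\nu\leq\mu$ if $\mu-\nu$ is a sum of positive roots.
For dominant $\xi$, let $V_\xi$ be the irreducible representation of $\GL_n(\mathbb{C})$ of highest weight $\xi$.
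Its weights are exactly the $\eps$ with $\eps^+\leq\xi$.

Put $\Lambda=\Fbar[\![u]\!]^n$.
For lattices $L',L\subset\Fbar(\!(u)\!)^n$, let $\inv(L',L)$ be the dominant $\nu$ such that $L'$ has a basis $(b_i)$ for which $(u^{\nu_i}b_i)$ is a basis of $L$.
We have the triangle inequality
\[
\inv(L'',L)\leq\inv(L'',L')+\inv(L',L).
\]
The variety $\Gr^\nu=\{L\mid\inv(\Lambda,L)=\nu\}$ is smooth of dimension $\sum_{r<s}(\nu_r-\nu_s)$.
It is open in the projective variety $\Gr^{\leq\nu}=\{L\mid\inv(\Lambda,L)\leq\nu\}$.

\subsubsection{Galois theory}
We write $G_K$ for the absolute Galois group of $K$ and $I_K$ for its inertia subgroup.
The cyclotomic character has Hodge--Tate weight $1$, and lifts take values in $\GL_n(\overline{\Z}_p)$.
Let $f=[k:\F_p]$ and $\cJ=\Z/f\Z$, and let $\phz$ be the Frobenius of $W(k)$.
Fix $\sigma_0:W(k)\hookrightarrow\cO$ and put $\sigma_j=\sigma_0\circ\phz^{-j}$.
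Let $\Sigma_j$ be the set of the $e$ embeddings $K\hookrightarrow E$ above $\sigma_j$.
For an $\cO$-algebra $R$ we have $W(k)\otimes_{\Z_p}R=\prod_{j\in\cJ}R$.
A superscript $(j)$ denotes the corresponding component, so that $(\phz x)^{(j)}=x^{(j-1)}$.
We fix a uniformizer $\pi$ of $K$, with minimal polynomial $P\in W(k)[u]$.

\section{Preliminaries}

\subsection{Breuil modules and strongly divisible modules}\label{sec:breuil}

Let $S$ be the $p$-adic completion of the divided power envelope of $W(k)[u]$ along $(P)$.
It has a divided power filtration, a Frobenius with $\phz(u)=u^p$, and the derivation $\partial=-u\frac{d}{du}$, which satisfies $\partial\phz=p\phz\partial$.
The element $c=\phz(P)/p$ is a unit.
Since $h<p-1$, the map $\phz_h=p^{-h}\phz$ sends $\Fil^hS$ to $S$, and
\begin{equation}\label{eq:split}
S=W(k)[u]_{\deg<eh}\oplus\Fil^hS,\qquad S/\Fil^hS=W(k)[u]/P^h.
\end{equation}
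Write $P=u^e+pG$.
Then $u^{ep}/p\in pS+\Fil^pS$, so the image of $c$ in $S/(p,\Fil^pS)=k[u]/u^{ep}$ is $\phz(G)$.
It is congruent modulo $u^p$ to a constant $c_0\in k^\times$.

For a complete local Noetherian $\cO$-algebra $R$ with finite residue field, put $\fS_R=(W(k)\otimes_{\Z_p}R)[\![u]\!]$.
Let $S_R$ be the $\mathfrak{m}_R$-adic completion of $S\otimes_{\Z_p}R$.
This is an $\fS_R$-algebra, and $\phz$, $\phz_h$, $\partial$ and \eqref{eq:split} extend $R$-linearly to it.
Put $\Sbar=(k\otimes_{\F_p}\F)[u]/u^{ep}$.

A \emph{strongly divisible module} (of weight $h$) is a finite free $S_\cO$-module $\Mhat$ with the following structures:
\begin{itemize}
\item a submodule $\Fil^h\Mhat\supset(\Fil^hS)\Mhat$ such that $\Mhat/\Fil^h\Mhat$ is $\cO$-flat;
\item a $\phz$-semilinear endomorphism $\phz_{\Mhat}$ such that $\phz_{\Mhat}(\Fil^h\Mhat)$ generates $p^h\Mhat$;
\item a derivation $N$ over $\partial$ such that $P\cdot N$ preserves $\Fil^h\Mhat$ and $N\phz_{\Mhat}=p\phz_{\Mhat}N$.
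\end{itemize}
A \emph{Breuil module} (of weight $h$) is a finite free $\Sbar$-module $\cM$ with the following structures:
\begin{itemize}
\item a submodule $\Fil^h\cM\supset u^{eh}\cM$;
\item a $\phz$-semilinear map $\phz_h:\Fil^h\cM\to\cM$ whose image generates $\cM$;
\item a derivation $N$ over $\partial$ such that $u^eN$ preserves $\Fil^h\cM$ and $\phz_h\circ u^eN=cN\circ\phz_h$.
\end{itemize}
If $\cM$ has rank $n$, we define the dominant tuples $\nu(\cM)^{(j)}\in\Z^n$ by
\[
(\cM/\Fil^h\cM)^{(j)}\cong\bigoplus_{i=1}^n\F[u]/u^{\nu(\cM)^{(j)}_i}.
\]

We use the following results of Breuil, Liu and Caruso.

\begin{thm}\label{thm:background}
There are covariant rank-preserving functors $\Tst$ from strongly divisible modules to representations of $G_K$ over $\cO$, and from Breuil modules to representations of $G_K$ over $\F$.
They commute with extensions of $E$ and with unramified extensions of $K$, and they have the following properties.
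\begin{enumerate}
\item The first is an equivalence onto the category of stable lattices in semistable representations with Hodge--Tate weights in $[0,h]$.
The Hodge type $\lambda$ of $\Tst(\Mhat)$ is determined by
\[
(\Mhat/\Fil^h\Mhat)^{(j)}[1/p]\cong\bigoplus_{\kappa\in\Sigma_j}\bigoplus_{i=1}^nE[u]/(u-\kappa(\pi))^{\lambda_{\kappa,i}}.
\]
\item The quotient $\Mhat/(\varpi,\Fil^pS)\Mhat$ is a Breuil module, with the structures induced by $\Fil^h\Mhat$, $p^{-h}\phz_{\Mhat}$ and $N$.
Its image under $\Tst$ is $\Tst(\Mhat)/\varpi$.
\item The second functor is fully faithful.
Every subrepresentation of $\Tst(\cM)$ is $\Tst(\cM')$ for a free direct summand $\cM'\subset\cM$ which is a Breuil module for the induced structures.
The quotient $\cM/\cM'$, with the image filtration, is a Breuil module giving the quotient representation.
\end{enumerate}
\end{thm}

For (1) and (2), see \cite{Bre,Liu}, the version with coefficients in \cite[\S\S3.1--3.2]{EGH}, and \cite[\S3.1]{CS} for the weights.
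Our functor is the contravariant functor of \cite{CS}, dualized and twisted by the $h$-th power of the cyclotomic character.
For (3), see \cite{Car} and \cite[\S2.3]{HLM}.
Part (3) is used only in \S\ref{sec:applications}.

\subsection{Description by matrices}

For a matrix $\Omega$, write $\nabla_\Omega=\partial+\Omega$.
This operator acts on column vectors, and on matrices column by column.

\begin{lemma}\label{lem:modp}
Let $\cM$ be a Breuil module of rank $n$.
There are an identification $\cM=\Sbar^n$ and matrices $A\in\Mat_n(\fS_\F)$ and $N_0\in\Mat_n(k\otimes\F)$ such that:
\begin{enumerate}
\item $u^{eh}A^{-1}$ and $\Theta=u^eA^{-1}\nabla_{N_0}(A)$ lie in $\Mat_n(\fS_\F)$;
\item $c_0N_0=\phz(\Theta(0))$;
\item $\Fil^h\cM=A\Sbar^n$, $\phz_h(Ax)=\phz(x)$ and $N=\partial+c^{-1}\phz(\Theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the theory of elementary divisors, $\Fil^h\cM$ is generated by $n$ elements.
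Their images under $\phz_h$ generate $\cM$ and hence form a basis.
Let $A$ be a lift to $\fS_\F$ of the matrix of the generators in this basis.
The first two formulas of (3) hold, and $u^{eh}A^{-1}$ is integral by Nakayama's lemma.

Write $N=\nabla_\Omega$ and lift $\Omega$ to $\Mat_n(\fS_\F)$.
The axioms for $N$ give $\Theta'\in\Mat_n(\fS_\F)$ with
\[
u^e\nabla_\Omega(A)\equiv A\Theta',\qquad c\,\Omega\equiv\phz(\Theta')\pmod{u^{ep}}.
\]
By the second congruence, $\Omega$ is congruent modulo $u^p$ to the constant matrix $N_0=c_0^{-1}\phz(\Theta'(0))$.
By the first, the entries of $\Theta'-\Theta$ lie in $(u^{e+p-eh},u^{ep-eh})\subset(u^e)$.
Thus $\Theta$ is integral, $\Theta(0)=\Theta'(0)$, and $\phz(\Theta)=\phz(\Theta')$ over $\Sbar$.
\end{proof}

\begin{lemma}\label{lem:sdm}
Let $A,B,\Omega,\Theta\in\Mat_n(\fS_\cO)$ and $\Omega'\in\Mat_n(\Fil^hS_\cO)$.
Assume that $AB=P^h$, that $P\nabla_\Omega(A)=A\Theta$, and that
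\begin{equation}\label{eq:frobenius}
\Omega+\Omega'=c^{-1}\phz(\Theta)+p\,c^{-h}\phz(B)\phz_h(\Omega')\phz(A).
\end{equation}
Then $\Mhat=S_\cO^n$ is a strongly divisible module for
\[
\Fil^h\Mhat=AS_\cO^n+(\Fil^hS_\cO)^n,\qquad
\phz_{\Mhat}(x)=c^{-h}\phz(B)\phz(x),\qquad
N=\nabla_{\Omega+\Omega'}.
\]
Its reduction is given by the formulas of Lemma \ref{lem:modp}(3), applied to $A$ and $\Theta$ modulo $\varpi$.
\end{lemma}

\begin{proof}
By \eqref{eq:split} we have $\Mhat/\Fil^h\Mhat=\fS_\cO^n/A\fS_\cO^n$.
This is $\cO$-flat because $A$ is injective modulo $\varpi$.
We have $\phz_{\Mhat}(Ax)=p^h\phz(x)$ and $\phz(\Fil^hS)\subset p^hS$, so $\phz_{\Mhat}(\Fil^h\Mhat)$ generates $p^h\Mhat$.
The operator $P\cdot N$ preserves $(\Fil^hS_\cO)^n$, and
\[
P\cdot N(A)=A\Theta+P\Omega'A.
\]
Hence it preserves $\Fil^h\Mhat$.

The map $N\phz_{\Mhat}-p\phz_{\Mhat}N$ is $\phz$-semilinear.
Since $AS_\cO^n\supset P^hS_\cO^n$ and $\phz(P)=pc$ is not a zero divisor, it is enough to check that this map kills the columns of $A$.
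We compute
\begin{align*}
\phz(P)\,N\phz_{\Mhat}(A)&=p^{h+1}c\,(\Omega+\Omega'),\\
\phz(P)\,p\,\phz_{\Mhat}N(A)&=p^{h+1}\big(\phz(\Theta)+p\,c^{1-h}\phz(B)\phz_h(\Omega')\phz(A)\big).
\end{align*}
These agree by \eqref{eq:frobenius}.
The last assertion follows by reducing \eqref{eq:frobenius} modulo $\varpi$ and noting that $\Fil^hS_\cO$ maps onto $u^{eh}\Sbar$.
\end{proof}

\section{Monodromy conditions}\label{sec:monodromy}

In this section we construct the local model and determine the points of its special fibre.
We fix $j\in\cJ$ and omit it from the notation.
Thus $P=\prod_{\kappa\in\Sigma}(u-\kappa(\pi))\in\cO[u]$.
We fix regular weights $\lambda=(\lambda_\kappa)_{\kappa\in\Sigma}$ in $[0,h]$ and put
\[
\mu=\sum_{\kappa\in\Sigma}\lambda_\kappa,\qquad\xi=\mu-e\eta.
\]
By regularity, $\xi$ is dominant with nonnegative entries, and $h\geq n-1$.

\subsection{The local model}\label{sec:model}

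Let $\Gr_h$ be the projective $\cO$-scheme whose $R$-points are the $R[u]$-modules $L$ such that $P^hR[u]^n\subset L\subset R[u]^n$ and $R[u]^n/L$ is locally free over $R$.
Such an $L$ is projective of rank $n$ over $R[u]$.
We identify $\Gr_h(\Fbar)$ with the set of lattices between $u^{eh}\Lambda$ and $\Lambda$.
Let $\A$ be the affine space over $\cO$ with $\A(R)=\Mat_n(R[u]/P^h)$.
It has relative dimension $ehn^2$.

For $\Omega\in\A(R)$, the operator $P\nabla_\Omega$ is a well defined $R$-linear endomorphism of $(R[u]/P^h)^n$.
Let
\[
\cN\subset\Gr_h\times\A
\]
be the closed subscheme defined by $P\nabla_\Omega(L)\subset L$.
An element $g\in\GL_n(\cO[\![u]\!])$ acts on $\cN$ by the gauge transformation
\begin{equation}\label{eq:gauge}
g\cdot(L,\Omega)=\big(gL,\ g\Omega g^{-1}-(\partial g)g^{-1}\big).
\end{equation}

Consider the locus of $(L,\Omega)\in\cN(\overline{\Q}_p)$ such that $L$ has elementary divisors $\lambda_\kappa$ at $u=\kappa(\pi)$ for every $\kappa$.
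Put $z=u-\kappa(\pi)$.
As $\kappa(\pi)\neq0$, the connection $\nabla_\Omega$ is nonsingular at $z=0$.
It has a unique fundamental matrix $H_\kappa\equiv1\pmod z$, and $H_\kappa$ modulo $z^h$ depends polynomially on $\Omega$.
The completion $L_\kappa$ of $L$ at $z=0$ is stable under $P\nabla_\Omega$ if and only if $H_\kappa^{-1}L_\kappa$ is stable under $z\frac{d}{dz}$, that is, graded.
This means that
\[
L_\kappa=H_\kappa\,g_\kappa\,z^{\lambda_\kappa}\,\overline{\Q}_p[\![z]\!]^n
\]
for a constant invertible matrix $g_\kappa$, which is unique modulo the lower triangular Borel subgroup.
Writing $\cB$ for the flag variety, we see that our locus is the image of an injective projective morphism
\begin{equation}\label{eq:generic}
(\cB^\Sigma\times\A)_E\longrightarrow\cN_E
\end{equation}
over $\A_E$.

Let $\cY_\lambda\subset\cN$ be the reduced closure of this image.
It is flat over $\cO$, and its generic fibre is geometrically integral of dimension $ed+ehn^2$.
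Its formation commutes with enlarging $E$, and it is stable under \eqref{eq:gauge}.

\subsection{Generic diagonal connections}\label{sec:generic}

In this subsection we work with reduced varieties over $\Fbar$.
Call $a\in\Fbar^n$ \emph{generic} if $a_r-a_s\notin\F_p$ for all $r\neq s$.
We regard $a$ as a diagonal matrix.
Let $Y_a$ be the set of lattices $L$ with $u^e\nabla_a(L)\subset L$, and put $Y_a^\nu=Y_a\cap\Gr^\nu$.
For $\eps\in\Z^n$, the element $a-\eps$ is again generic and $u^{-\eps}\nabla_au^\eps=\nabla_{a-\eps}$.
Therefore
\begin{equation}\label{eq:translate}
\{L\in Y_a\mid\inv(u^\eps\Lambda,L)=\nu\}=u^\eps\,Y^\nu_{a-\eps}.
\end{equation}
Let $g\in\GL_n(\Fbar[\![u]\!])$ and $\Phi=g^{-1}\nabla_a(g)$.
Then $gu^\nu\Lambda$ lies in $Y_a$ if and only if
\begin{equation}\label{eq:conditions}
\Phi_{rs}\in u^{\nu_r-\nu_s-e}\,\Fbar[\![u]\!]\qquad\text{for all }r<s.
\end{equation}

The next lemma is a variant of the smoothness arguments in \cite{GKM} and \cite[\S4.2]{MLM}.

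\begin{lemma}\label{lem:strata}
Let $a$ be generic and $\nu$ dominant.
Then $Y_a^\nu$ contains $u^{w\nu}\Lambda$ for every $w\in W$, and it is smooth of pure dimension $\sum_{r<s}\min(e,\nu_r-\nu_s)$.
If all gaps of $\nu$ are at most $e$, then $Y_a^\nu$ is irreducible.
\end{lemma}

\begin{proof}
The variety $Y_a^\nu$ is closed in $\Gr^\nu$.
It is stable under $T$ and under the loop rotations $u\mapsto tu$.
Every nonempty closed subset of $\Gr^\nu$ which is stable under these two groups contains some $u^{w\nu}\Lambda$.
Indeed, letting $t\to0$ moves $gu^\nu\Lambda$ to the point $g(0)u^\nu\Lambda$ of the projective variety $\GL_n\cdot u^\nu\Lambda$, and Borel's fixed point theorem applies there.

For large $l$, the orbit map from the algebraic group $\GL_n(\Fbar[u]/u^l)$ to $\Gr^\nu$ is smooth and surjective.
On this group, \eqref{eq:conditions} consists of $\sum_{r<s}\max(0,\nu_r-\nu_s-e)$ equations.
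They hold at $g=w$, where $\Phi$ is the diagonal matrix $a'=w^{-1}aw$.
The differential of $g\mapsto\Phi$ at $w$ is $X\mapsto\partial X+[a',X]$.
It multiplies the coefficient of $u^m$ in $X_{rs}$ by $a'_r-a'_s-m$, which is nonzero for $r\neq s$.
So $Y_a^\nu$ is smooth of the stated dimension at each $u^{w\nu}\Lambda$.
The set of points where this fails is closed and stable, hence empty.

In the same way, every connected component contains some $u^{w\nu}\Lambda$.
Suppose that all gaps are at most $e$.
Let $G_i\cong\GL_2$ be the subgroup of constant matrices acting on the coordinates $i$ and $i+1$, and let $s_i\in G_i$ be the transposition.
Every $g\in wG_i$ satisfies \eqref{eq:conditions}.
Hence $u^{w\nu}\Lambda$ and $u^{ws_i\nu}\Lambda$ lie in the same component.
It follows that $Y_a^\nu$ is connected, and therefore irreducible.
\end{proof}

Let $Z_{a,\eps}$ be the closure of $u^\eps Y^{e\eta}_{a-\eps}$.
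By Lemma \ref{lem:strata} it is irreducible of dimension $ed$.

\begin{prop}\label{prop:components}
If $a$ is generic, then
\[
Y_a\cap\Gr^{\leq\mu}=\bigcup_{\eps^+\leq\xi}Z_{a,\eps}.
\]
\end{prop}

\begin{proof}
Write $Y(\eps,\nu)$ for the variety \eqref{eq:translate}.
Call the pair $(\eps,\nu)$ \emph{admissible} if $\eps^++\nu\leq\mu$.
In that case $Y(\eps,\nu)\subset\Gr^{\leq\mu}$ by the triangle inequality.
This proves that the right hand side is contained in the left hand side.

Conversely, let $L\in Y_a\cap\Gr^{\leq\mu}$.
There are admissible pairs with $L\in Y(\eps,\nu)$, since we may take $\eps=0$.
Choose one for which $\nu_1-\nu_n$ is minimal.
We claim that all gaps of $\nu$ are at most $e$.

Suppose that $\nu_i-\nu_{i+1}>e$, and write $L=u^\eps gu^\nu\Lambda$.
By \eqref{eq:conditions}, the $(r,s)$ entry of $g(0)^{-1}(a-\eps)g(0)$ vanishes for $r\leq i<s$.
So the span of the last $n-i$ columns of $g(0)$ is stable under $a-\eps$, and it is therefore a coordinate subspace.
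Its preimage in $\Lambda$ is $gu^{\omega_i}\Lambda$, which thus equals $u^\delta\Lambda$ for some $\delta\in W\omega_i$.
Hence $L\in Y(\eps+\delta,\nu-\omega_i)$.
This pair is admissible because $(\eps+\delta)^+\leq\eps^++\omega_i$.
This contradicts minimality and proves the claim.

Now let $(\eps,\nu)$ be any admissible pair whose gaps are at most $e$, and suppose that $\nu_i-\nu_{i+1}<e$.
All gaps of $\mu$ are at least $e$, so $\zeta=\mu-\nu-\omega_i$ is dominant.
By admissibility, $\eps$ is a weight of $V_{\zeta+\omega_i}\subset V_\zeta\otimes V_{\omega_i}$.
Hence there is $w\in W$ such that $(\eps-w\omega_i)^+\leq\zeta$.
In other words, the pair
\[
(\eps',\nu')=(\eps-w\omega_i,\ \nu+\omega_i)
\]
is admissible, and its gaps are again at most $e$.
Every $L'\in Y(\eps,\nu)$ satisfies $\inv(u^{\eps'}\Lambda,L')\leq\nu'$.
Equality is an open condition, and it holds at the point $L'=u^{\eps+w\nu}\Lambda$.
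Since $Y(\eps,\nu)$ is irreducible, it lies in the closure of $Y(\eps',\nu')$.

After finitely many such steps all gaps equal $e$.
Moving a multiple of $(1,\dots,1)$ from $\nu$ to $\eps$, we find that $L$ lies in the closure of $Y(\eps,e\eta)$ for an admissible pair $(\eps,e\eta)$.
Admissibility of this pair says that $\eps^+\leq\xi$.
\end{proof}

\subsection{Topological flatness}

\begin{prop}\label{prop:limit}
If $a$ is generic and $L\in Y_a\cap\Gr^{\leq\mu}$, then $(L,a)\in\cY_\lambda(\Fbar)$.
\end{prop}

\begin{proof}
Enlarge $E$ and lift $a$ to $\tilde a\in\cO^n$.
Let $X_\lambda\subset\Gr_h$ be the reduced closure of the image of $\cB_E^\Sigma\times\{\tilde a\}$ under \eqref{eq:generic}.
Then $X_\lambda\times\{\tilde a\}\subset\cY_\lambda$.
The scheme $X_\lambda$ is $T$-stable, projective and flat over $\cO$, of relative dimension $ed$.

Its geometric special fibre lies in $Y_a\cap\Gr^{\leq\mu}$.
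To see the second containment, lift a point to a finite extension $\cO'$ of $\cO$, and let $A\in\Mat_n(\cO'[\![u]\!])$ be a basis matrix for the lifted lattice.
Each $r\times r$ minor of $A$ is divisible by
\[
\prod_{\kappa\in\Sigma}(u-\kappa(\pi))^{\lambda_{\kappa,n-r+1}+\dots+\lambda_{\kappa,n}},
\]
and the cokernel of $A$ is free over $\cO'$ of rank $\sum_i\mu_i$.
Reducing these two statements gives the bound by $\mu$.
By Proposition \ref{prop:components}, the cycle of the geometric special fibre can therefore be written as
\[
\sum_{\eps^+\leq\xi}m_\eps[Z_{a,\eps}],\qquad m_\eps\geq0.
\]
It suffices to show that every $m_\eps$ is positive.

Let $\cL$ be the $T$-equivariant line bundle $\det(R[u]^n/L)$ on $\Gr_h$.
For a $T$-stable cycle $Z$ in a geometric fibre of $\Gr_h$, put
\[
I(Z)=\int_Z\exp\big(c_1^T(\cL)\big)\in\Q[\![x_1,\dots,x_n]\!],
\]
where the integral is the pushforward to a point in equivariant Chow theory \cite{EdG}.
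The function $I$ is additive in $Z$.
It takes the same value on the two fibres of $X_\lambda$, because its coefficients are intersection numbers of line bundles on the flat proper $\cO$-schemes $X_\lambda\times^T(\mathbf{A}^l\setminus0)^n$, for $l$ large.
Call this common value $I_\lambda$.

Write $t^\eps=\exp(\sum_i\eps_ix_i)$.
The map from $\cB^\Sigma_E$ to the generic fibre of $X_\lambda$ is birational.
It is $T$-equivariant, since the $H_\kappa$ are diagonal.
At the fixed point indexed by $(w_\kappa)\in W^\Sigma$, the bundle $\cL$ has weight $\sum_\kappa w_\kappa\lambda_\kappa$.
The localization formula \cite{EdG} gives
\[
I_\lambda=\pm\prod_{\kappa\in\Sigma}\frac{\sum_{w\in W}\sgn(w)\,t^{w\lambda_\kappa}}{\prod_{r<s}(x_r-x_s)},
\]
with a sign independent of $\lambda$ and $a$.
Let $I_\eta\neq0$ be the value obtained when all $\lambda_\kappa$ equal $\eta$.
By the Weyl character formula, $I_\lambda/I_\eta$ is the character of $\bigotimes_\kappa V_{\lambda_\kappa-\eta}$.

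Apply the preceding discussion to $a-\eps$, with all weights equal to $\eta$.
The special fibre is nonempty and is supported on $Z_{a-\eps,0}$.
So $I_\eta=r_\eps I(Z_{a-\eps,0})$ for some integer $r_\eps\geq1$.
If $\eps^+\leq\xi$, the entries of $\eps$ are nonnegative, and
\[
\det(\Lambda/u^\eps L)\cong\det(\Lambda/u^\eps\Lambda)\otimes\det(\Lambda/L).
\]
Hence $I(Z_{a,\eps})=t^\eps I(Z_{a-\eps,0})$.
Altogether,
\[
\sum_{\eps^+\leq\xi}\frac{m_\eps}{r_\eps}\,t^\eps=\operatorname{ch}\Big(\bigotimes_{\kappa\in\Sigma}V_{\lambda_\kappa-\eta}\Big).
\]
The tensor product contains $V_\xi$, and the $t^\eps$ are linearly independent.
Thus $m_\eps>0$ whenever $\eps^+\leq\xi$.
\end{proof}

\begin{thm}\label{thm:flat}
We have
\[
\cY_\lambda(\Fbar)=\{(L,\Omega)\in\cN(\Fbar)\mid\inv(\Lambda,L)\leq\mu\}.
\]
\end{thm}

\begin{proof}
The argument with minors in the proof of Proposition \ref{prop:limit} applies to any lattice over $\cO'$ with elementary divisors $\lambda$ on the generic fibre.
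This gives the inclusion $\subset$.

For the converse, fix a dominant $\nu\leq\mu$, and let $\cN^\nu$ be the locus in the geometric special fibre of $\cN$ where $L\in\Gr^\nu$.
Its fibre over $u^\nu\Lambda$ is the linear space of matrices $\Phi$ satisfying \eqref{eq:conditions}.
The connected group $\GL_n(\Fbar[u]/u^{eh})$ acts on $\cN^\nu$ by \eqref{eq:gauge}, and it acts transitively on $\Gr^\nu$.
So $\cN^\nu$ is irreducible.
The locus where the eigenvalues of $\Omega(0)$ form a generic tuple is open in $\cN^\nu$.
It is nonempty, as it contains $(u^\nu\Lambda,a)$ for every generic $a$.
Since $\cY_\lambda$ is closed, it is enough to treat a point $(L,\Omega)$ of this locus.

After a constant gauge transformation, $\Omega(0)=a$ is diagonal and generic.
Suppose that $\Omega\equiv a\pmod{u^m}$, with $0<m<eh$.
The gauge transformation $1+u^mX$ adds $mX+[X,a]$ to the coefficient of $u^m$ in $\Omega$.
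The map $X\mapsto mX+[X,a]$ is bijective, because $0<m<p$ and $a$ is generic.
By induction, $(L,\Omega)=g\cdot(L',a)$ for some $g\in\GL_n(\Fbar[u]/u^{eh})$ and some $L'\in Y_a^\nu$.
By Proposition \ref{prop:limit}, $(L',a)$ lies in $\cY_\lambda$.
Lifting $g$ to $\GL_n(\cO[\![u]\!])$ and using gauge invariance, we conclude that $(L,\Omega)$ does too.
\end{proof}

\section{Semistable lifts}

In this section we impose compatibility with Frobenius.
We first bound the dimension of the resulting locus in characteristic $p$, and then deduce the lifting theorem.

\subsection{A dimension estimate}

Let $(L,\Omega)\in\cN(\Fbar)$.
The operator $u^e\nabla_\Omega$ preserves $L$ and $uL$, so it induces an endomorphism $\theta$ of $L/uL$.
This endomorphism is nilpotent, because
\[
(u^e\nabla_\Omega)^{h+1}L\subset u^{e(h+1)}\Lambda\subset uL.
\]
For nilpotent conjugacy classes $\bO,\bO'\subset\Mat_n(\Fbar)$, let $\cN(\bO,\bO')$ be the variety of those $(L,\Omega)$ for which $\Omega$ is a constant matrix in $\bO$ and $\theta$ has class $\bO'$.

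\begin{lemma}\label{lem:dimension}
We have $\dim\cN(\bO,\bO')\leq ed+\frac12(\dim\bO+\dim\bO')$.
\end{lemma}

\begin{proof}
Let $Q$ be the variety of quadruples $(L,\Omega,F,F')$ such that:
\begin{itemize}
\item $(L,\Omega)\in\cN(\Fbar)$, and $\Omega$ is constant and nilpotent;
\item $F$ is an $\Omega$-stable complete flag in $\Fbar^n$;
\item $F'$ is a $\theta$-stable complete flag in $L/uL$.
\end{itemize}
The variety of complete flags stable under an element of $\bO$ has dimension $d-\frac12\dim\bO$ \cite{Spa}.
So the fibres of $Q$ over $\cN(\bO,\bO')$ have dimension $2d-\frac12(\dim\bO+\dim\bO')$, and it suffices to prove that $\dim Q\leq(e+2)d$.
The group $\GL_n$ acts on $Q$, and it acts transitively on the flags $F$.
We may therefore take $F$ to be the standard flag, so that $\Omega$ is strictly upper triangular, and prove the bound $(e+1)d$ for the remaining data.

The pair $(L,F')$ is a chain of lattices $L=L_0\supset L_1\supset\dots\supset L_n=uL$, each stable under $u^e\nabla_\Omega$.
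By the Iwasawa decomposition, $L_i=Uu^{\gamma(i)}\Lambda$ for an upper triangular unipotent matrix $U$ over $\Fbar(\!(u)\!)$ and some $\gamma(i)\in\Z^n$.
Here $\gamma(0)\in[0,eh]^n$, because $u^{eh}\Lambda\subset L\subset\Lambda$, and $\gamma(i)-\gamma(0)\in\{0,1\}^n$.
There are finitely many possible sequences $\gamma$, and we fix one.

Put $m_{rs}=\max_i(\gamma(i)_r-\gamma(i)_s)$, so that $m_{rs}\leq eh+1$.
A matrix $X$ preserves all the lattices $u^{\gamma(i)}\Lambda$ if and only if $X_{rs}\in u^{m_{rs}}\Fbar[\![u]\!]$ for all $r,s$.
Multiplying $U$ on the right by unipotent matrices of this form, in order of increasing $s-r$, we may assume that $U_{rs}$ has no terms of degree at least $m_{rs}$ for $r<s$.
Moreover $u^{\gamma(0)_s}U_{rs}$ is integral, because $L\subset\Lambda$.
Thus
\[
U_{rs}=\sum_{-eh\leq m<m_{rs}}U_{rs,m}u^m\qquad(r<s).
\]
Since $eh<p$, no exponent in this range other than $0$ is divisible by $p$.

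Put $\Phi=U^{-1}\nabla_\Omega(U)$.
Stability of the chain says that $\Phi_{rs}\in u^{m_{rs}-e}\Fbar[\![u]\!]$.
We have
\[
\Phi_{rs}=\partial U_{rs}+\Omega_{rs}+\sum_{r<l<s}(\Omega_{rl}U_{ls}-U_{rl}\Phi_{ls}).
\]
The last sum depends only on the entries of $U$ and $\Omega$ in positions $(r',s')$ with $s'-r'<s-r$.
Once these are given, the condition on $\Phi_{rs}$ determines $U_{rs,m}$ for all nonzero $m<m_{rs}-e$.
If $m_{rs}-e>0$, it also determines $\Omega_{rs}$.
In position $(r,s)$, the coefficients left undetermined are therefore among the $U_{rs,m}$ with $m_{rs}-e\leq m<m_{rs}$ and one more.
The extra one is $U_{rs,0}$ if $m_{rs}-e>0$, and $\Omega_{rs}$ otherwise.
Each of the $d$ positions thus contributes at most $e+1$ to the dimension.
\end{proof}

\subsection{The lifting theorem}

Let $\lambda$ be a regular Hodge type in $[0,h]$.
For $j\in\cJ$, let $\cY^{(j)}$ be the local model of \S\ref{sec:model} for the weights $(\lambda_\kappa)_{\kappa\in\Sigma_j}$.
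Let
\[
\widetilde\cY\longrightarrow\prod_{j\in\cJ}\cY^{(j)}
\]
be the $\GL_n^{\cJ}$-torsor of bases $\beta^{(j)}$ of the modules $L^{(j)}/uL^{(j)}$, where the product is taken over $\cO$.
The scheme $\widetilde\cY$ is integral, flat and of finite type over $\cO$, of relative dimension
\begin{equation}\label{eq:reldim}
f(ed+n^2)+fehn^2.
\end{equation}
On its special fibre, let $\theta^{(j)}$ be the matrix of $u^e\nabla_{\Omega^{(j)}}$ in the basis $\beta^{(j)}$.
Let $\cZ\subset\widetilde\cY_\F$ be the closed subscheme defined by
\begin{equation}\label{eq:Z}
c_0^{(j)}\,\Omega^{(j)}=\theta^{(j-1)}\qquad(j\in\cJ).
\end{equation}
These are identities of polynomial matrices modulo $u^{eh}$, and in particular they force each $\Omega^{(j)}$ to be constant.

\begin{prop}\label{prop:Z}
We have $\dim\cZ\leq f(ed+n^2)$.
\end{prop}

\begin{proof}
At a geometric point of $\cZ$, every $\Omega^{(j)}$ is constant and nilpotent.
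Consider the stratum where $\Omega^{(j)}$ lies in a given class $\bO_j$ for all $j$.
Nilpotent classes are stable under scaling, so \eqref{eq:Z} gives $(L^{(j)},\Omega^{(j)})\in\cN(\bO_j,\bO_{j+1})$.
Once these pairs are fixed, \eqref{eq:Z} confines $\beta^{(j)}$ to a torsor under the centralizer of $\Omega^{(j+1)}$.
By Lemma \ref{lem:dimension}, the stratum has dimension at most
\[
\sum_{j\in\cJ}\Big(ed+\tfrac12\dim\bO_j+\tfrac12\dim\bO_{j+1}+n^2-\dim\bO_{j+1}\Big)=f(ed+n^2).\qedhere
\]
\end{proof}

\begin{thm}\label{thm:main}
Let $\lambda$ be a regular Hodge type in $[0,h]$, and let $\cM$ be a Breuil module of rank $n$.
The following are equivalent:
\begin{enumerate}
\item after a finite extension of $E$, the module $\cM$ is the reduction of a strongly divisible module of Hodge type $\lambda$;
\item $\nu(\cM)\leq\mu(\lambda)$.
\end{enumerate}
Consequently, $\rhobar:G_K\to\GL_n(\Fbar)$ has a semistable lift of Hodge type $\lambda$ if and only if, for $\F$ large enough, it comes from a Breuil module satisfying (2).
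\end{thm}

\begin{proof}
Assume (1), and choose a basis of the strongly divisible module $\Mhat$.
By \eqref{eq:split} and Theorem \ref{thm:background}(1), each $(\Mhat/\Fil^h\Mhat)^{(j)}$ defines an $\cO$-point of $\Gr_h$ whose generic fibre has elementary divisors $(\lambda_\kappa)_{\kappa\in\Sigma_j}$.
The argument with minors in the proof of Proposition \ref{prop:limit} gives (2).

Assume (2).
Let $\overline A$, $N_0$ and $\overline\Theta$ be the matrices given by Lemma \ref{lem:modp}.
Let $\overline L^{(j)}$ be the lattice spanned by the columns of $\overline A^{(j)}$.
It is stable under $u^e\nabla_{N_0^{(j)}}$, and its position relative to the standard lattice is $\nu(\cM)^{(j)}$.
By Theorem \ref{thm:flat}, $(\overline L^{(j)},N_0^{(j)})\in\cY^{(j)}(\F)$.
The columns of $\overline A^{(j)}$ give a basis of $\overline L^{(j)}/u\overline L^{(j)}$, so we obtain a point $x\in\widetilde\cY(\F)$.
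It lies in $\cZ$ by Lemma \ref{lem:modp}(2).

Let $R$ be the completed local ring of $\widetilde\cY$ at $x$.
By \eqref{eq:reldim},
\[
\dim R=1+f(ed+n^2)+fehn^2.
\]
Let $(L,\Omega,\beta)$ be the universal object over $R$.
We represent $\Omega$ by a matrix of polynomials of degree less than $eh$.
Each $L^{(j)}\otimes_{R[u]}R[\![u]\!]$ is free over the local ring $R[\![u]\!]$, so it has a basis lifting the columns of $\overline A^{(j)}$.
After changing this basis by an element of $1+\Mat_n(\mathfrak{m}_R)$, we may assume that it induces $\beta^{(j)}$.
We obtain matrices $A,B,\Theta\in\Mat_n(\fS_R)$ with
\[
AB=P^h,\qquad P\nabla_\Omega(A)=A\Theta.
\]
The matrices $A$ and $\Theta$ lift $\overline A$ and $\overline\Theta$, and $\Theta^{(j)}(0)\equiv\theta^{(j)}\pmod\varpi$.

We now solve \eqref{eq:frobenius}.
For $y\in S_R$, let $[y]$ be its polynomial component in the decomposition \eqref{eq:split}, and use the same notation for matrices.
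For $\Omega'\in\Mat_n(\Fil^hS_R)$, let $C(\Omega')$ be the right hand side of \eqref{eq:frobenius}.
Then \eqref{eq:frobenius} is equivalent to the two equations
\[
\Omega'=C(\Omega')-[C(\Omega')],\qquad\Omega=[C(\Omega')].
\]
The first has the form $\Omega'=X+p\,\ell(\Omega')$, where $X$ is fixed and $\ell$ is an $R$-linear endomorphism of the $\mathfrak{m}_R$-adically complete module $\Mat_n(\Fil^hS_R)$.
It has the unique solution $\Omega'=\sum_{i\geq0}p^i\ell^i(X)$.
With this choice of $\Omega'$, let $\mathfrak{a}\subset R$ be the ideal generated by the coefficients of the entries of $\Omega-[C(\Omega')]$.
There are $fehn^2$ such coefficients.

Modulo $\varpi$, the map $y\mapsto[y]$ is the quotient map to $(k\otimes R/\varpi)[u]/u^{eh}$.
It kills $u^p$, because $eh<p$.
Therefore
\[
[C(\Omega')]\equiv c_0^{-1}\phz(\Theta(0))\pmod\varpi.
\]
Comparing with \eqref{eq:Z}, we see that $\mathfrak{a}\subset\mathfrak{m}_R$ and that $R/(\varpi,\mathfrak{a})$ is the completed local ring of $\cZ$ at $x$.
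By Krull's height theorem and Proposition \ref{prop:Z},
\[
\dim R/\mathfrak{a}\geq1+f(ed+n^2)>\dim R/(\varpi,\mathfrak{a}).
\]
So $\varpi$ is not nilpotent in $R/\mathfrak{a}$.
A maximal ideal of $(R/\mathfrak{a})[1/p]$ then gives a local homomorphism $R/\mathfrak{a}\to\cO'$, where $\cO'$ is the ring of integers of a finite extension of $E$.

The images of $A,B,\Omega,\Theta,\Omega'$ satisfy the hypotheses of Lemma \ref{lem:sdm} over $\cO'$.
Let $\Mhat$ be the resulting strongly divisible module.
By Lemmas \ref{lem:modp} and \ref{lem:sdm}, its reduction is $\cM$ with extended coefficients.
The module $(\Mhat/\Fil^h\Mhat)^{(j)}$ is the cokernel of $A^{(j)}$, and $A^{(j)}$ comes from an $\cO'$-point of $\cY^{(j)}$.
The generic fibre of $\cY^{(j)}$ is the image of \eqref{eq:generic}, so $\Mhat$ has Hodge type $\lambda$ by Theorem \ref{thm:background}(1).
This proves (1).

The final assertion follows from parts (1) and (2) of Theorem \ref{thm:background}.
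\end{proof}

\section{Applications}\label{sec:applications}

In this section we draw consequences of Theorem \ref{thm:main} whose statements do not involve Breuil modules.
Throughout, $\lambda$ is a regular Hodge type in $[0,h]$ and $\rhobar:G_K\to\GL_n(\Fbar)$ is continuous.

\subsection{Change of weight}

\begin{cor}\label{cor:weight}
Let $\lambda'$ be any Hodge type in $[0,h]$ with $\mu(\lambda')\leq\mu(\lambda)$.
If $\rhobar$ has a semistable lift of Hodge type $\lambda'$, then it has one of Hodge type $\lambda$.
\end{cor}

\begin{proof}
The proof of (1)$\Rightarrow$(2) in Theorem \ref{thm:main} does not use regularity.
So the given lift yields a Breuil module $\cM$ for $\rhobar$ with $\nu(\cM)\leq\mu(\lambda')\leq\mu(\lambda)$.
Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{rmk}\label{rmk:examples}
Take $K=\Q_p$, $2\leq n<p$ and $\lambda=\eta$, and let $\overline\chi$ be the mod $p$ cyclotomic character.
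If $n=2m+1$, then the twist by $\overline\chi^m$ of any unramified representation of dimension $n$ has a semistable lift with weights $0,1,\dots,n-1$.
By \cite{FL}, it has no crystalline lift with these weights.
If $n=2g$, the corollary also applies to the twist by $\overline\chi^{g-1}$ of the $p$-torsion of a $g$-dimensional abelian variety with semistable reduction.
\end{rmk}

\begin{rmk}\label{rmk:irregular}
Let $\overline\cX^{\mathrm{ss},\lambda}$ be the reduced special fibre of the semistable Emerton--Gee stack of Hodge type $\lambda$.
Corollary \ref{cor:weight} says that $\overline\cX^{\mathrm{ss},\lambda'}\subset\overline\cX^{\mathrm{ss},\lambda}$.
In particular, for regular Hodge types in $[0,h]$ this substack depends only on $\mu(\lambda)$.

Regularity cannot be omitted.
Take $p\geq7$, $e=2$, $f=1$ and $n=2$.
The Hodge types $((1,0),(1,0))$ and $((2,0),(0,0))$ have the same $\mu$, but by \cite[Theorem 4.8.14]{EG} the corresponding substacks have dimensions $2$ and $1$.
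\end{rmk}

\subsection{Restriction to inertia}

\begin{cor}\label{cor:inertia}
Let $\rhobar':G_K\to\GL_n(\Fbar)$ be continuous, with $\rhobar'|_{I_K}\cong\rhobar|_{I_K}$.
If $\rhobar$ has a semistable lift of Hodge type $\lambda$, then so does $\rhobar'$.
\end{cor}

\begin{proof}
Some power of a Frobenius lift acts trivially in both representations.
Hence $\rhobar|_{G_{K'}}\cong\rhobar'|_{G_{K'}}$ for a finite unramified extension $K'/K$.
Let $\rho$ be the given lift, and let $\cM$ be the Breuil module it provides for $\rhobar$.
The representation $\Ind_{G_{K'}}^{G_K}(\rho|_{G_{K'}})$ is semistable with weights in $[0,h]$, and its reduction contains $\rhobar'$.
By Theorem \ref{thm:background}(3), $\rhobar'$ comes from a Breuil module $\cM'$.
By full faithfulness over $K'$, the modules $\cM$ and $\cM'$ become isomorphic after base change to $K'$.
So $\nu(\cM')=\nu(\cM)\leq\mu(\lambda)$, and Theorem \ref{thm:main} applies.
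\end{proof}

\subsection{The converse to the inequality of Caruso and Savitt}\label{sec:tame}

Let $K_m/K$ be the unramified extension of degree $m$, with residue field $k_m$.
Each embedding $\iota:k_m\hookrightarrow\Fbar$ determines a fundamental character $\psi_\iota$ of $I_K$.
By Lubin--Tate theory, there is a crystalline character of $G_{K_m}$ with any prescribed labelled weights $(b_\kappa)$, and it is unique up to unramified twist.
Its reduction restricts on $I_K$ to $\prod_\iota\psi_\iota^{a_\iota}$, where $a_\iota$ is the sum of the $b_\kappa$ with $\kappa$ above $\iota$.

An irreducible representation of $G_K$ of dimension $m$ over $\Fbar$ has the form $\Ind_{G_{K_m}}^{G_K}\chi$.
Write $\chi|_{I_K}=\prod_\iota\psi_\iota^{a_\iota}$ with $0\leq a_\iota\leq p-1$, not all equal to $p-1$.
The \emph{tame inertia weights} at $j\in\cJ$ are the $m$ integers $a_\iota$ with $\iota$ above $\sigma_j$.
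For general $\rhobar$, let $\ti(\rhobar)^{(j)}\in\Z^n$ be the dominant tuple formed by the tame inertia weights at $j$ of all its Jordan--H\"older factors.
These tuples are unchanged by unramified base change: the tuple at an embedding of the larger residue field equals the tuple at its restriction to $k$.

\begin{thm}\label{thm:tame}
If $\rhobar$ has a semistable lift of Hodge type $\lambda$, then $\ti(\rhobar)\leq\mu(\lambda)$.
If $\rhobar$ is semisimple, the converse holds.
\end{thm}

\begin{proof}
The first assertion is the labelled form of \cite[Th\'eor\`eme 1.1]{CS}, and we follow the d\'evissage used there.
After an unramified base change, $\rhobar$ is a successive extension of characters $\chi_1,\dots,\chi_n$.
The lift gives a Breuil module $\cM$ with $\nu(\cM)\leq\mu(\lambda)$.
By Theorem \ref{thm:background}(3), $\cM$ has a flag whose graded pieces $\cM_i$, with the induced filtrations, are Breuil modules for the $\chi_i$.
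Put $a_i^{(j)}=\nu(\cM_i)^{(j)}\in[0,eh]$.
In a basis adapted to the flag, $\Fil^h\cM^{(j)}$ is spanned by the columns of a triangular matrix with diagonal entries $u^{a_i^{(j)}}$.
Its principal minors show that $(a^{(j)})^+\leq\nu(\cM)^{(j)}$.

Write each $a_i^{(j)}$ as a sum of $e$ integers in $[0,h]$.
By Theorem \ref{thm:main} in rank one, $\chi_i$ is the reduction of a semistable, hence crystalline, character with these weights.
As $eh<p-1$, the tame inertia weight of $\chi_i$ at $j$ is $a_i^{(j)}$.
Thus $\ti(\rhobar)^{(j)}=(a^{(j)})^+\leq\mu(\lambda)^{(j)}$.

Conversely, suppose that $\rhobar$ is semisimple and $\ti(\rhobar)\leq\mu(\lambda)$.
Then all tame inertia weights of $\rhobar$ lie in $[0,eh]$.
Number the elements of each $\Sigma_j$ as $\kappa_{j,0},\dots,\kappa_{j,e-1}$.
Let $\Ind_{G_{K_m}}^{G_K}\chi$ be an irreducible summand of $\rhobar$, with exponents $a_\iota$.
The embeddings of $K_m$ correspond to the pairs $(\iota,\kappa_{j,i})$ with $\iota$ above $\sigma_j$.
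We have
\[
\sum_{i=0}^{e-1}\left\lfloor\frac{a_\iota+i}{e}\right\rfloor=a_\iota,
\]
and each term lies in $[0,h]$.
So $\chi$ has a crystalline lift with weight $\lfloor(a_\iota+i)/e\rfloor$ at $(\iota,\kappa_{j,i})$.

Inducing these lifts and taking their direct sum gives a crystalline lift of $\rhobar$, of some Hodge type $\lambda'$ in $[0,h]$.
The functions $a\mapsto\lfloor(a+i)/e\rfloor$ are nondecreasing, so the weights at the $e$ embeddings in $\Sigma_j$ are put in dominant order by the same permutation.
Hence $\mu(\lambda')=\ti(\rhobar)\leq\mu(\lambda)$, and Corollary \ref{cor:weight} gives a semistable lift of Hodge type $\lambda$.
\end{proof}

\begin{thebibliography}{LLHLM23}

\bibitem[Bar21]{Bar}
R.~Bartlett, \emph{Degenerating products of flag varieties and applications to the Breuil--M\'ezard conjecture}, arXiv:2108.04094.

\bibitem[BLL23]{BeLL}
J.~Bergdall, B.~Levin, and T.~Liu, \emph{Reductions of $2$-dimensional semistable representations with large $\mathcal{L}$-invariant}, J. Inst. Math. Jussieu \textbf{22} (2023), 2619--2644.

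\bibitem[BGK26]{BGK}
B.~Bhatt, T.~Gee, and M.~Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.

\bibitem[Bre99]{Bre}
C.~Breuil, \emph{Repr\'esentations semi-stables et modules fortement divisibles}, Invent. Math. \textbf{136} (1999), 89--122.

\bibitem[BM02]{BM}
C.~Breuil and A.~M\'ezard, \emph{Multiplicit\'es modulaires et repr\'esentations de $\GL_2(\Z_p)$ et de $\mathrm{Gal}(\overline{\Q}_p/\Q_p)$ en $\ell=p$}, Duke Math. J. \textbf{115} (2002), 205--310.

\bibitem[Car06]{Car}
X.~Caruso, \emph{Repr\'esentations semi-stables de torsion dans le cas $er<p-1$}, J. Reine Angew. Math. \textbf{594} (2006), 35--92.

\bibitem[CL11]{CL}
X.~Caruso and T.~Liu, \emph{Some bounds for ramification of $p^n$-torsion semi-stable representations}, J. Algebra \textbf{325} (2011), 70--96.

\bibitem[CS09]{CS}
X.~Caruso and D.~Savitt, \emph{Polygones de Hodge, de Newton et de l'inertie mod\'er\'ee des repr\'esentations semi-stables}, Math. Ann. \textbf{343} (2009), 773--789; numbering as in arXiv:0801.3166.

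\bibitem[CG26]{CG}
A.~Chitrao and E.~Ghate, \emph{Reduction mod $p$ of semi-stable representations of some super-Breuil weights}, arXiv:2604.16867.

\bibitem[EdG98]{EdG}
D.~Edidin and W.~Graham, \emph{Localization in equivariant intersection theory and the Bott residue formula}, Amer. J. Math. \textbf{120} (1998), 619--636.

\bibitem[EG23]{EG}
M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Annals of Mathematics Studies, vol.~215, Princeton University Press, 2023.

\bibitem[EGH13]{EGH}
M.~Emerton, T.~Gee, and F.~Herzig, \emph{Weight cycling and Serre-type conjectures for unitary groups}, Duke Math. J. \textbf{162} (2013), 1649--1722.

\bibitem[FLH23]{FLH}
T.~Feng and B.~V. Le~Hung, \emph{Mirror symmetry and the Breuil--M\'ezard conjecture}, preprint, 2023.

\bibitem[FL82]{FL}
J.-M. Fontaine and G.~Laffaille, \emph{Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{15} (1982), 547--608.

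\bibitem[GKM06]{GKM}
M.~Goresky, R.~Kottwitz, and R.~MacPherson, \emph{Purity of equivalued affine Springer fibers}, Represent. Theory \textbf{10} (2006), 130--146.

\bibitem[GP19]{GP}
L.~Guerberoff and C.~Park, \emph{Semistable deformation rings in even Hodge--Tate weights}, Pacific J. Math. \textbf{298} (2019), 299--374.

\bibitem[HP25]{HP}
S.~Han and C.~Park, \emph{On families of strongly divisible modules of rank $2$}, arXiv:2503.03994.

\bibitem[Hel20]{Helm}
D.~Helm, \emph{Curtis homomorphisms and the integral Bernstein center for $\GL_n$}, Algebra Number Theory \textbf{14} (2020), 2607--2645.

\bibitem[HLM17]{HLM}
F.~Herzig, D.~Le, and S.~Morra, \emph{On mod $p$ local-global compatibility for $\GL_3$ in the ordinary case}, Compos. Math. \textbf{153} (2017), 2215--2286.

\bibitem[KR03]{KR}
R.~Kottwitz and M.~Rapoport, \emph{On the existence of $F$-crystals}, Comment. Math. Helv. \textbf{78} (2003), 153--184.

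\bibitem[LLHLM23]{MLM}
D.~Le, B.~V. Le~Hung, B.~Levin, and S.~Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. \textbf{231} (2023), 1277--1488.

\bibitem[Liu08]{Liu}
T.~Liu, \emph{On lattices in semi-stable representations: a proof of a conjecture of Breuil}, Compos. Math. \textbf{144} (2008), 61--88.

\bibitem[Par14]{Park}
C.~Park, \emph{Reduction modulo $p$ of certain semi-stable representations}, arXiv:1404.2362.

\bibitem[Spa76]{Spa}
N.~Spaltenstein, \emph{The fixed point set of a unipotent transformation on the flag manifold}, Indag. Math. \textbf{38} (1976), 452--456.

\end{thebibliography}

\end{document}
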